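\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amscd}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\font\cyr=wncyr10 at 12pt
\newcommand{\sha}{\mbox{\cyr X}}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\QZ}{\QQ_p/\ZZ_p}
\newcommand{\CO}{\mathcal O}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CG}{\mathcal G}
\newcommand{\CW}{\mathcal W}
\newcommand{\CX}{\mathcal X}
\newcommand{\CY}{\mathcal Y}
\newcommand{\HM}{H_{\mathcal M}}
\newcommand{\TT}{\mathfrak T}
\newcommand{\tors}{\mathrm{tors}}
\newcommand{\fl}{\mathrm{fl}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Cl}{Cl}
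\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Torsion cycles and the symmetric square]{Torsion cycles on
arithmetic threefolds and the Tate--Shafarevich group of the
symmetric square}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $E$ be a semistable elliptic curve without complex multiplication
over a totally real field $F$, and $\CX$ the self-product of its smooth
model. Suppose that $F$ has odd degree or that $E$ has a place of bad
reduction. We prove that, away from an explicit finite set of primes,
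the primitive torsion in $\CH^2(\CX)$ is generated by vertical cycles
and is isomorphic to the Tate--Shafarevich group which Bloch and Kato
attach to $\Sym^2E$. For $F=\QQ$ this gives a class number formula for
Mildenhall's group in terms of $L(\Sym^2E,2)$. We also prove that
$\CH^2$ has finite torsion subgroup, as predicted by Bass' conjecture,
for every regular proper arithmetic threefold whose generic fibre is
dominated by the square of a non-CM elliptic curve over a totally real
field.
\end{abstract}

\maketitle

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

The subject of this paper is the torsion in the Chow group of
one-cycles on an integral model of $E\times E$, where $E$ is an elliptic
curve over a totally real field. The motivic form of Bass' conjecture
predicts that this torsion is finite. We prove that it is, and for
semistable $E$ admitting a parametrization by a Shimura curve over a
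suitable extension, we compute its primitive part away from a finite set
of primes. The answer is the Tate--Shafarevich group of the symmetric
square of $E$. The proof bounds the group of cycles from both sides.
The theorem of Merkurjev and Suslin embeds it in a Selmer group, which
is controlled by the method of Taylor and Wiles. In the other
direction, a reciprocity map sends the vertical cycles onto the dual of
a second Selmer group. The two Selmer groups have the same order, so
both maps are bijective.

\subsection{Some history}

The Chow groups of a regular scheme of finite type over $\ZZ$ are
expected to be finitely generated. For divisors this follows from the
Mordell--Weil theorem and the finiteness of class numbers, and for
zero-cycles on arithmetic surfaces it is due to Bloch~\cite{Bl} and
Kato--Saito~\cite{KS}. The first open case in characteristic zero is
that of one-cycles on an arithmetic threefold, where even the finiteness
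of the torsion is not known in general. Bloch's method, combined with
the theorem of Merkurjev and Suslin~\cite{MS}, expresses torsion in
codimension two through \'etale cohomology (see \cite{CSS}).
Colliot-Th\'el\`ene and Raskind~\cite{CR} and Salberger used it to
prove finiteness when the generic fibre $X$ has $H^2(X,\CO_X)=0$.

The basic example with $H^2(X,\CO_X)\neq0$ is $X=E\times E$. For a
modular elliptic curve over $\QQ$, Mildenhall~\cite{Mi} studied the
group $\Sigma$ of cycle classes supported in the closed fibres of a
smooth model, as an analogue of the ideal class group. He showed by
means of modular units that $\Sigma$ is a torsion group, and that it is
finite if $E$ has complex multiplication. Flach~\cite{Fl2} used the same
relations, together with global duality, to annihilate the Selmer group
of $\Sym^2E$ by the modular degree. Langer and Saito~\cite{LS} went on
to prove the finiteness of the $p$-primary torsion of $\CH^2(X)$ for
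semistable $E/\QQ$ and good primes $p\geq5$. There are results of the
same kind for primes of multiplicative reduction~\cite{La}, for CM
curves~\cite{LR} and for the Fermat quartic~\cite{Ot}, and Saito and
Sato~\cite{SS} relate the general problem to the $p$-adic regulator.

These theorems treat one prime at a time, over $\QQ$ or a small abelian
field. As far as we know, they leave undetermined the structure and the
order of $\Sigma$ for non-CM curves. On the Galois side much more is
known. The order of the Selmer group of $\Sym^2E$ over $\QQ$ was found
by Wiles and Taylor~\cite{Wi,TW}, and in greater generality by Diamond,
Flach and Guo~\cite{DFG}. Over totally real fields we have the
$R=T$ theorems of Fujiwara~\cite{Fu}, the finiteness theorem of Newton
and Thorne~\cite{NT} and the bounds of Khare and Patrikis~\cite{KP}. Our
purpose is to show that this Selmer group \emph{is} a group of algebraic
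cycles, in the way that the Galois group of the Hilbert class field is
a group of ideal classes.

Our reciprocity map is the one underlying \cite{Fl2}, and the relations
of \S\ref{sec:rel} are modelled on those of \cite{Mi} and \cite{Fl2}.
As a Shimura curve has no modular units, we use the ratio of the two
pull-backs of a differential form to a Hecke correspondence. (See
\cite{Wa} for another version of Flach's classes on Shimura curves over
$\QQ$.) The embedding in a Selmer group follows the plan of \cite{LS}
and \cite{La}. In place of their syntomic computations we give duality
arguments, which apply to every prime and which are exact at the
integral level under mild hypotheses.

\subsection{The framework}\label{ss:frame}

We write $M\{p\}$ for the $p$-primary torsion of an abelian group $M$.
Unless otherwise stated, $F$ is a totally real field and $E$ is a
semistable elliptic curve over $F$ with $\End(E_{\bar F})=\ZZ$. We use
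the following notation:
\begin{itemize}
\item $S$ is the set of places of bad reduction, and
$n_v=-\ord_v j(E)$ for $v\in S$;
\item $U=\Spec\CO_F\setminus S$, and $\CE/U$ is the elliptic curve
extending $E$;
\item $\CX=\CE\times_U\CE$, with generic fibre $X$ and closed fibres
$\CX_v=\CE_v\times\CE_v$;
\item $\Sigma$ is the kernel of $\CH^2(\CX)\to\CH^2(X)$.
\end{itemize}
If $x$ is an endomorphism of $\CE_v$, then its graph $\Gamma(x)$ is a
curve in $\CX_v$ and defines an element of $\Sigma$.

Let $\sigma_1$ and $\sigma_2$ be the inversions on the two factors of
$\CX$, let $s$ be the exchange of the factors, and put
$$\varepsilon=(1-\sigma_1)(1-\sigma_2)(1-s).$$
Then $\varepsilon^2=8\varepsilon$, and $\varepsilon/8$ is the projector
onto the symmetric square of $H^1(E)$. We call the image of
$\varepsilon$ the \emph{primitive part}. The complementary part of
$\CH^2(\CX)$ comes from the surface $\CE$, whose Chow groups are
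classical (see the proof of Proposition~\ref{prop:fin}). We define
$$\Cl(E)=(\varepsilon\Sigma)_\tors .$$
For $F=\QQ$ this is all of $\varepsilon\Sigma$
(Remark~\ref{rem:Q}).

For a prime $p$, let $T=\Sym^2T_pE$ and let $W$ be the module of
endomorphisms of $T_pE$ of trace zero. Put $A=T\otimes\QZ$ and
$A^*=W\otimes\QZ$. The Tate--Shafarevich group $\sha(T)$ of \cite{BK} is
the quotient of the Selmer group $H^1_f(F,A)$ by its divisible part. In
our situation the divisible part is zero (Theorem~\ref{thm:selmer}).

\subsection{The main theorems}

We call $p$ \emph{admissible} if it is odd, it is unramified in $F$, and
$G_F\to\GL(T_pE)$ is surjective. By Serre's theorem~\cite{Se}, all but
finitely many primes are admissible. Our principal result is the
following.

\begin{theorem} (=Theorem~\ref{thm:main})
Suppose that $[F:\QQ]$ is odd or that $S\neq\emptyset$, and let $p$ be
admissible. Then there is a canonical isomorphism
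$$\Cl(E)\{p\}\cong\sha(T).$$
If $p$ divides none of the $n_v$, then $\Cl(E)\{p\}$ is the whole
primitive part of $\CH^2(\CX)\{p\}$.
\label{thm:main0}
\end{theorem}

The proof also gives generators and relations for $\Cl(E)\{p\}$, and
shows that the $p$-adic regulator is surjective with integral
coefficients (Corollary~\ref{coro:reg}). Over $\QQ$ we obtain a class
number formula for Mildenhall's group.

\begin{theorem} (=Theorem~\ref{thm:formula})
Let $E/\QQ$ be semistable of conductor $N$, and let $p\nmid N$ be
admissible. Then the order of $(\varepsilon\Sigma)\{p\}$ is the $p$-part
of the rational number
$$\frac{N\,L(\Sym^2E,2)}{2\pi\,\Omega\,\prod_{\ell\mid N}t_\ell}.$$
\label{thm:formula0}
\end{theorem}

Here $\Omega$ is the covolume of the N\'eron lattice, and $t_\ell$ is a
local factor, defined in \S\ref{ss:Q}, which is $1$ unless
$p\mid n_\ell$. For example, the curve of conductor $389$ has
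$(\varepsilon\Sigma)\{5\}\cong\ZZ/5\ZZ$.

The upper bound in the proof of Theorem~\ref{thm:main0} holds, up to a
finite error, with no condition on $F$ or $p$. It leads to the following
case of Bass' conjecture, in which $E$ need not be semistable.

\begin{theorem} (=Theorem~\ref{thm:bass})
Let $\CY$ be a connected regular scheme of dimension three, proper and
flat over $\ZZ$. Suppose there is a dominant rational map
$E\times_FE\dashrightarrow\CY\otimes\QQ$, where $E$ is any elliptic
curve without complex multiplication over any totally real field $F$.
Then the torsion subgroup of $\CH^2(\CY)$ is finite.
\label{thm:bass0}
\end{theorem}

This applies in particular to all regular proper models of $E\times E$
and of its Kummer surface. We prove nothing about the rank of
$\CH^2(\CY)$, and we do not determine the structure of the torsion at
primes which are not admissible.

\section{Generalities on Selmer groups and cycles}\label{sec:gen}

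\subsection{Galois representations}\label{ss:gal}

Fix a prime $p$, which may be $2$. We regard $T$ as a quotient of
$T_pE\otimes T_pE$. If $\langle\ ,\ \rangle$ is the Weil pairing and
$a\in\End(T_pE)$, then the form $\langle ax,y\rangle$ is symmetric if and
only if $\tr a=0$. This identifies $W$ with $\Hom(T,\ZZ_p(1))$.

For a finite place $v$, the groups $H^1_f(F_v,T)$ and $H^1_f(F_v,A)$
are the preimage and the image of $H^1_f(F_v,T\otimes\QQ)$, and
similarly for $W$ and $A^*$. By \cite[Prop.~3.8]{BK}, $H^1_f(F_v,A)$ is
the exact annihilator of $H^1_f(F_v,W)$ under local duality, and the
same holds for $A^*$ and $T$. If $v\in U$ and $v\nmid p$, these groups
consist of the unramified classes, and the residue map is an isomorphism
\begin{equation}\label{eq:res}
H^1(F_v,T)/H^1_f(F_v,T)\cong T(-1)^{\Frob_v}.
\end{equation}
The global groups $H^1_f(F,\cdot)$ are defined by these conditions at
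all finite places.

\subsection{Motivic cohomology}\label{ss:mot}

Let $\CY$ be smooth over a field or a Dedekind ring, and write
$\HM^i(\CY,\cdot)$ for the hypercohomology of Bloch's cycle complexes.
These groups have localization sequences (\cite{Le}, \cite[\S3]{Ge}).
Since $\HM^4(\CY,\ZZ(2))=\CH^2(\CY)$, there is an exact sequence
\begin{equation}\label{eq:bock}
0\to\HM^3(\CY,\ZZ(2))\otimes\QZ\to\HM^3(\CY,\QZ(2))
\to\CH^2(\CY)\{p\}\to0,
\end{equation}
and a similar one with finite coefficients. If $p$ is invertible on
$\CY$, the map to \'etale cohomology
\begin{equation}\label{eq:MS}
\HM^3(\CY,\ZZ/p^n(2))\to H^3(\CY,\mu_{p^n}^{\otimes2})
\end{equation}
is injective (\cite{MS}, \cite[Thm.~1.2]{Ge}). A class in its image
vanishes on a dense open set, because $\HM^3(k,\ZZ/p^n(2))=0$ for a
field $k$.

If $\CY$ is smooth over the ring of integers of a finite extension of
$\QQ_p$, we use the $p$-adic \'etale Tate twists $\TT_n(r)$ of
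\cite{Sa}. They extend the sheaves $\mu_{p^n}^{\otimes r}$, and they
have products and proper push-forwards which extend the usual ones on
the generic fibre \cite[Thms.~1.1.1, 1.1.2]{Sa}. By
\cite[Thm.~1.3]{Ge} (see \cite[\S1.4]{Sa}), $\TT_n(r)$ is the \'etale
sheafification of $\ZZ/p^n(r)$. In particular, motivic classes on $\CY$
have classes in $H^*(\CY,\TT_n(r))$, and $H^*(\CY,\TT_n(1))$ is the
flat cohomology $H^*_\fl(\CY,\mu_{p^n})$.

\begin{lemma}\label{lem:fg}
Let $\CY$ be a connected regular separated scheme of dimension three,
flat and of finite type over $\ZZ$, and let $m\geq1$.
\begin{enumerate}
\item The kernel of $\CH^2(\CY)\to\CH^2(\CY[1/m])$ is finitely
generated.
\item The $m$-torsion of $\CH^2(\CY)$ is finite.
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel in (1) is generated by the groups $\CH_1$ of finitely many
surfaces over finite fields. After removing finitely many curves, such a
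surface (with its reduced structure) is open in a smooth projective
surface, whose Picard group is finitely generated. This proves (1). For
(2) we may therefore assume that $\CY$ is smooth over $\ZZ[1/m]$. The
$m$-torsion is then a subquotient of the finite group
$H^3(\CY,\mu_m^{\otimes2})$, by the injectivity of (\ref{eq:MS}).
\end{proof}

For an elliptic curve $E_k$ over any field $k$ we have
\begin{equation}\label{eq:pic}
\Pic(E_k\times E_k)=\mathrm{pr}_1^*\Pic(E_k)\oplus
\mathrm{pr}_2^*\Pic(E_k)\oplus\End(E_k),
\end{equation}
where the last summand consists of the classes trivial on both axes, and
the graph $\Gamma(x)$ has last component $x$. The operator $\varepsilon$
kills the first two summands. On the third, $\sigma_i$ acts by $-1$ and
$s$ by the Rosati involution, so that $\varepsilon x=4(x-\bar x)$.

\subsection{The class map}\label{ss:class}

Let $K$ be a field containing $F$, and $f:X_K\to\Spec K$ the structure
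map. Multiplication by $p^n$ makes $E$ a torsor over itself under
$E_n=E[p^n]$. Let $t_i\in H^1(X_K,E_n)$ be the pull-back of its class by
the $i$-th projection. Define
$$\cl:H^3(X_K,\mu_{p^n}^{\otimes2})\to H^1(K,T/p^n)$$
by sending $\xi$ to the image of
$f_*(\xi\cup t_1\cup t_2)\in H^1(K,E_n\otimes E_n)$. These maps are
compatible as $n$ varies. We also write $\cl$ for the resulting maps
$$\HM^3(X_K,\QZ(2))\to H^1(K,A),\qquad
\HM^3(X_K,\ZZ(2))\to H^1(K,T),$$
and for their composites with restriction from a model of $X_K$. The
second map is the $p$-adic regulator.

\begin{lemma}\label{lem:kunneth}
Let $\xi\in H^3(X_K,\mu_{p^n}^{\otimes2})$. If $\cl(\xi)=0$, then
$\varepsilon\xi=0$.
\end{lemma}

\begin{proof}
The origin of $E$ splits $R\Gamma(E_{\bar K},\ZZ/p^n)$ as the sum of its
cohomology groups $H^i[-i]$. By the K\"unneth formula we can write
$\xi=\sum\xi_{ij}$ with
$$\xi_{ij}\in H^{3-i-j}(K,H^i\otimes H^j(2)).$$
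The involutions $\sigma_1$ and $\sigma_2$ act on $\xi_{ij}$ by $(-1)^i$
and $(-1)^j$. As $t_1$ and $t_2$ vanish along the respective origins,
$f_*(\xi\cup t_1\cup t_2)$ is equal, up to sign, to
$\xi_{11}\in H^1(K,E_n\otimes E_n)$. On this summand $s$ acts by
$-\tau$, where $\tau(x\otimes y)=y\otimes x$. Hence
$\varepsilon\xi=4(1+\tau)\xi_{11}$, and $1+\tau$ factors through
$T/p^n$.
\end{proof}

\begin{lemma}\label{lem:inj}
Let $\xi\in\HM^3(\CX,\QZ(2))$. If $\cl(\xi)=0$, then
$8\varepsilon\xi=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:kunneth} and the injectivity of (\ref{eq:MS}),
$\varepsilon\xi$ restricts to zero on $X$. It therefore comes from the
sum over $v\in U$ of the groups $\HM^1(\CX_v,\QZ(1))=\Pic(\CX_v)\{p\}$.
These are killed by $\varepsilon$, by (\ref{eq:pic}), so
$8\varepsilon\xi=\varepsilon^2\xi=0$.
\end{proof}

\section{The local conditions}\label{sec:local}

In this section we show that motivic classes satisfy the local
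conditions of Bloch and Kato. Let $v$ be a finite place, $K=F_v$, and
$\CO$ the ring of integers of $K$. Put $\CX_{(v)}=\CX\times_U\Spec\CO$
if $v\in U$, and $\CX_{(v)}=X_K$ if $v\in S$.

\begin{prop}\label{prop:local}
There is an integer $c_v\geq0$ such that
$$p^{c_v}\alpha\cup\cl(\xi)=0\quad\text{in }H^2(K,\mu_{p^n})$$
for all $n\geq 1$, all $\xi\in\HM^3(\CX_{(v)},\ZZ/p^n(2))$ and all
$\alpha\in H^1_f(K,W)$. We can take $c_v=0$ in each of the following
cases:
\begin{itemize}
\item $v\in U$ and $v\nmid p$;
\item $v\in U$, $v\mid p$, and $K/\QQ_p$ has ramification index less
than $p-1$;
\item $v\in S$ and $p\nmid 2n_v$.
\end{itemize}
\end{prop}

By local duality this has the following consequence.

\begin{coro}\label{coro:local}
\begin{enumerate}
\item If $\xi\in\HM^3(\CX_{(v)},\QZ(2))$, then
$p^{c_v}\cl(\xi)\in H^1_f(K,A)$.
\item If $\xi\in\HM^3(\CX_{(v)},\ZZ(2))$, then
$\cl(\xi)\in H^1_f(K,T)$.
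\end{enumerate}
\end{coro}

The proof of the proposition occupies the rest of the section. It starts
from the projection formula
\begin{equation}\label{eq:proj}
\alpha\cup\cl(\xi)=\pm f_*\bigl(\xi\cup(\alpha\cup t_1\cup t_2)\bigr),
\end{equation}
where $\alpha\cup t_1\cup t_2$ is regarded as a class in
$H^3(X_K,\mu_{p^n})$.

\subsection{Good reduction}

Let $v\in U$. If $v\nmid p$, then $\xi$, $t_1$ and $t_2$ are \'etale
classes on $\CX_{(v)}$. Thus $\cl(\xi)$ and $\alpha$ are both
unramified, and their product is zero.

Suppose that $v\mid p$, and let $G$ be the $p$-divisible group of $\CE$
over $\CO$. The class $\alpha$ defines an extension
$$0\to T_pE\to T'\to T_pE\to0$$
in which $T'\otimes\QQ$ is crystalline with Hodge--Tate weights $0$ and
$1$. By the theorem of Breuil and Kisin \cite[Thm.~0.3]{Ki1}, such a
representation comes from a $p$-divisible group over $\CO$. After an
isogeny we have $T'=T_pG'$, and by Tate's theorem \cite[Thm.~4]{Ta2} the
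extension is induced by a complex $G\to G'\to G$.

If the ramification index is less than $p-1$, this complex is a short
exact sequence, by \cite[Cor.~3.3.6]{Ra}. In general let
$N_c\subset G'[p^c]$ be the flat closure of the image of $E[p^c]$. The
proof of \cite[Prop.~12]{Ta2} shows that for large $c$ the groups
$N_{c+n}/N_c$ form a closed $p$-divisible subgroup of $G'/N_c$. This
subgroup and the quotient by it are isomorphic to $G$, again by Tate's
theorem, and the resulting extension of Tate modules has class
$p^c\alpha$. Since $H^1_f(K,W)$ is finitely generated, it is now enough
to prove that $\alpha\cup\cl(\xi)=0$ when $\alpha$ is the class of a
short exact sequence of $p$-divisible groups.

In that case the sequence $0\to G[p^n]\to G'[p^n]\to G[p^n]\to0$ is
exact, and gives a connecting map $\delta$ in flat cohomology. The
classes $t_i$ extend to $H^1_\fl(\CX_{(v)},G[p^n])$. Using the Weil
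pairing, we form
$$\beta=\delta(t_1)\cup t_2\in H^3_\fl(\CX_{(v)},\mu_{p^n})
=H^3(\CX_{(v)},\TT_n(1)).$$
The restriction of $\beta$ to $X_K$ is $\pm\alpha\cup t_1\cup t_2$.
Moreover $\xi$ has a class in $H^3(\CX_{(v)},\TT_n(2))$. So the right
side of (\ref{eq:proj}) is, up to sign, the restriction to $K$ of
$$f_*(\xi\cup\beta)\in H^2(\CO,\TT_n(1))=H^2_\fl(\CO,\mu_{p^n}).$$
This group is zero, as $\CO$ has trivial Picard and Brauer groups.

\subsection{Multiplicative reduction}

Let $v\in S$. Restriction to an extension of $K$ multiplies local
invariants by the degree, so at the cost of a factor $2$ we may assume
that $E_K=\GG_m/q^\ZZ$ is a Tate curve, with $\ord_vq=n_v$. We have an
exact sequence
$$0\to\ZZ_p(1)\to T_pE\stackrel{\lambda}{\to}\ZZ_p\to0$$
and an inclusion $\nu:\ZZ_p(1)\to W$, given by $\nu(z)(x)=\lambda(x)z$.
The proposition follows from the next two lemmas.

\begin{lemma}\label{lem:tate1}
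If $\alpha\in\nu(H^1(K,\ZZ_p(1)))$, then $\alpha\cup\cl(\xi)=0$.
\end{lemma}

\begin{proof}
Write $\alpha=\nu(u)$ and $\chi_i=\lambda(t_i)\in H^1(X_K,\ZZ/p^n)$.
Then $\alpha\cup t_1\cup t_2=\pm u\cup\chi_1\cup\chi_2$, so by
(\ref{eq:proj}) it suffices to show that $\xi\cup\chi_1\cup\chi_2=0$.
The class $\xi$ comes from cohomology with supports in a closed curve
$Z\subset X_K$. We are therefore reduced to proving that
$\chi_1\cup\chi_2$ restricts to zero in $H^2(Z,\ZZ/p^n)$.

The $\chi_i$ are pull-backs of the class of the covering
$\GG_m/q^{p^n\ZZ}\to\GG_m/q^\ZZ$. This extends to an \'etale covering of
the minimal regular model $\bar\CE$ of $E_K$. On the special fibre it is
the covering of a N\'eron polygon by one with $p^n$ times as many sides.
It splits over every point of the special fibre, and so is locally
trivial there for the Nisnevich topology.

Let $\mathcal Z$ be the closure of $Z$ in $\bar\CE\times_\CO\bar\CE$,
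and $Z_0$ its special fibre, which has dimension one. The $\chi_i$
extend to $\mathcal Z$, and their restrictions to $Z_0$ come from
$H^1_{\rm Nis}(Z_0,\ZZ/p^n)$. Their product on $Z_0$ thus comes from
$H^2_{\rm Nis}(Z_0,\ZZ/p^n)=0$. By proper base change the product
vanishes on $\mathcal Z$, and hence on $Z$.
\end{proof}

\begin{lemma}\label{lem:tate2}
Let $Q=W/\nu(\ZZ_p(1))$. The image of $H^1_f(K,W)$ in $H^1(K,Q)$ is
finite, and it is zero if $p\nmid2n_v$.
\end{lemma}

\begin{proof}
The module $Q$ is an extension of $\ZZ_p(-1)$ by $\ZZ_p$. If
$v\nmid p$, then $H^1_f(K,W)$ is finite because $H^0(K,W)=0$. If
$v\mid p$, the monodromy operator of $W\otimes\QQ$ has rank two, so that
$D_{\rm cris}(W\otimes\QQ)=D_{\rm cris}(\QQ_p(1))$. On this space
$1-\varphi$ is bijective. Hence $H^1_f(K,W\otimes\QQ)$ is the image of
the exponential map \cite[Cor.~3.8.4]{BK}. The tangent space of
$Q\otimes\QQ$ is zero, so this image dies in $H^1(K,Q\otimes\QQ)$. In
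both cases $H^1_f(K,W)$ maps into the finite group $H^1(K,Q)_\tors$.

This last group is a quotient of $H^0(K,Q\otimes\QZ)/(\QZ)$. Suppose
that $p\nmid2n_v$. Then $q$ is not a $p$-th power in $K(\mu_p)$, so some
element of $G_K$ acts on $E[p]$ as a non-trivial transvection. It acts
non-trivially on $Q/p$. Therefore $H^0(K,Q/p)$ has order $p$, and
$H^0(K,Q\otimes\QZ)=\QZ$.
\end{proof}

\section{The Taylor--Wiles method and finiteness}\label{sec:tw}

In this section we bound the Selmer groups for all $p$ at once, and
deduce Theorem~\ref{thm:bass0}.

\subsection{The Selmer groups}\label{ss:selmer}

We use Taylor's potential modularity theorem, in the form of
\cite[Thm.~5.4.1]{BLGGT}: there is a finite totally real Galois
extension $F'/F$ over which $E$ is modular. By Langlands' base change,
$E$ is then modular over every subfield $F''\supset F$ of $F'$ with
$\Gal(F'/F'')$ solvable, and modularity is preserved by cyclic totally
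real extensions.

\begin{theorem}\label{thm:selmer}
\begin{enumerate}
\item The groups $H^1_f(F,A)$, $H^1_f(F,A^*)$ and $H^1_f(F,T)$ are
finite for every $p$.
\item For odd $p$, the first two have the same order.
\item The first two are zero for all but finitely many $p$.
\end{enumerate}
\end{theorem}

\begin{proof}
Newton and Thorne \cite[Thm.~B]{NT} prove that $H^1_f(F,W\otimes\QQ)=0$
for every $p$ and every non-CM elliptic curve over a totally real field.
The tangent spaces of $W\otimes\QQ$ at the places above $p$ have total
dimension $[F:\QQ]$, each complex conjugation fixes a line in
$W\otimes\QQ$, and neither $W$ nor $T$ has global invariants. The Euler
characteristic formula \cite[II.2.2.2]{FP} therefore gives
$H^1_f(F,T\otimes\QQ)=0$. This proves (1). Given (1), Flach's
generalization of the Cassels--Tate pairing \cite{Fl1} is a perfect
pairing between $H^1_f(F,A)$ and $H^1_f(F,A^*)$, which proves (2).

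For (3) it suffices to treat $A^*$. The assertion is a consequence of
Fujiwara's minimal $R=T$ theorem \cite[Thm.~11.1]{Fu}; we recall the
argument. Restriction to an extension of degree prime to $p$ is
injective on Selmer groups. So we may assume that $E$ is modular, of
conductor $\mathfrak n$ say, and that $[F:\QQ]$ is even. Consider the
forms of weight two, trivial central character and level
$U_0(\mathfrak n)$ on the totally definite quaternion algebra which is
split at all finite places. Excluding finitely many primes, we assume:
\begin{itemize}
\item $p\geq7$ is admissible and prime to $\mathfrak n$;
\item $p\nmid n_v(\mathrm Nv^2-1)$ for all $v\in S$;
\item no other system of Hecke eigenvalues in this space is congruent to
that of $E$ modulo a prime above $p$.
\end{itemize}
Let $\Lambda$ be the ring of Witt vectors of $\FF_{p^2}$, and let $M$ be
the module of $\Lambda$-valued forms, localized at the maximal ideal
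attached to $E[p]$. By multiplicity one, $M$ is free of rank one over
$\Lambda$.

Let $R$ be the universal $\Lambda$-algebra for deformations of $E[p]$
which have cyclotomic determinant, are unramified outside
$\mathfrak np$, and are flat above $p$. The corresponding local framed
deformation rings are formally smooth. Above $p$ this follows from
Fontaine--Laffaille theory. At $v\in S$ it holds because $H^2(F_v,W/p)$
is dual to $H^0(F_v,T/p)=H^0(F_v,\FF_p(2))=0$. The Taylor--Wiles
construction (\cite{TW}; see \cite[\S3]{Ki2} or \cite[\S5]{Gee} for this
form of it) thus provides a power series ring $R_\infty$ over $\Lambda$,
a surjection $R_\infty\to R$, an ideal $\mathfrak a$ in its kernel, and a
finite $R_\infty$-module $M_\infty$ of depth $\dim R_\infty$ with
$M_\infty/\mathfrak aM_\infty\cong M$. As observed by Diamond~\cite{Di}
and Fujiwara, the Auslander--Buchsbaum formula implies that $M_\infty$ is
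free. Hence $M$ is free over $R_\infty/\mathfrak a$, which forces
$R_\infty/\mathfrak a=R=\Lambda$.

An element of order $p$ in $H^1_f(F,A^*)$ would come from a non-zero
class in $H^1(F,W/p)$ which is locally the reduction of a class in
$H^1_f(F_v,W)$. Such a class is a non-zero tangent vector to $R/pR$, so
there is none.
\end{proof}

\subsection{The self-product}

\begin{prop}\label{prop:fin}
\begin{enumerate}
\item For odd $p$, the class map and (\ref{eq:bock}) induce an injection
$$\theta:\varepsilon\CH^2(\CX)\{p\}\to H^1(F,A).$$
\item The group $\CH^2(\CX)_\tors$ is finite.
\end{enumerate}
\end{prop}

\begin{proof}
Put $H=\HM^3(\CX,\QZ(2))$. By Corollary~\ref{coro:local}, the elements
of $\cl(H)$ are unramified outside $S$ and the places above $p$ and
$\infty$, and $p^c\cl(H)\subset H^1_f(F,A)$, where $c=\max c_v$. By
Theorem~\ref{thm:selmer}, $\cl(H)$ is a subgroup of finite exponent in a
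cofinitely generated $\ZZ_p$-module, so it is finite. For all but
finitely many $p$ we have $c=0$ and $\cl(H)=0$. Lemma~\ref{lem:inj} now
shows that $8\varepsilon H$ is finite for all $p$ and zero for almost
all $p$.

If $p$ is odd, then $\varepsilon H$ is finite and $\cl$ is injective on
it. Apply the projector $\varepsilon/8$ to (\ref{eq:bock}). The first
term becomes a finite divisible group, so
$\varepsilon H\cong\varepsilon\CH^2(\CX)\{p\}$. This proves (1).

We also see that $8\varepsilon(\CH^2(\CX)_\tors)$ is finite. Now use the
identity
$$8-\varepsilon=4(1+\sigma_1)+2(1+\sigma_2)(1-\sigma_1)
+(1+s)(1-\sigma_1)(1-\sigma_2).$$
For $g=\sigma_1$, $\sigma_2$ or $s$, the quotient of $\CX$ by $g$ is a
$\mathbb P^1$-bundle over $\CE$. The quotient map $h$ is finite and flat,
and $1+g=h^*h_*$. Thus $1+g$ factors through
$\CH^2(\CE)\oplus\CH^1(\CE)$, which is finitely generated by
\cite{Bl,KS} and the Mordell--Weil theorem. It follows that
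$(8-\varepsilon)(\CH^2(\CX)_\tors)$ is finite. Hence so is
$64\,\CH^2(\CX)_\tors$, and (2) follows from Lemma~\ref{lem:fg}.
\end{proof}

\subsection{Other arithmetic threefolds}

\begin{theorem}\label{thm:bass}
Let $\CY$ be a connected regular scheme of dimension three, proper and
flat over $\ZZ$. Suppose there is a dominant rational map
$E\times_FE\dashrightarrow\CY\otimes\QQ$, where $E$ is any elliptic
curve without complex multiplication over any totally real field $F$.
Then $\CH^2(\CY)_\tors$ is finite.
\end{theorem}

\begin{proof}
By weak approximation and Krasner's lemma, $E$ becomes semistable over a
totally real extension of $F$. We may thus assume that it is semistable.
By Lemma~\ref{lem:fg}(2) it suffices to bound the exponent of
$\CH^2(\CY)_\tors$.

Choose a composite $b:\tilde X\to X$ of blow-ups at closed points such
that the rational map becomes a morphism $\psi$, of degree $d$ say. Take
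a proper integral model of $\tilde X$ which maps to $\CY$ and to a
projective $\CO_F$-scheme extending $\CX$. By \cite[Thm.~8.2]{dJ} this
model has an alteration $\CW$, of degree $d'$ say, which is regular and
projective over $\ZZ$. We obtain proper morphisms $h:\CW\to\CY$ and
$g:\CW_U\to\CX$. As a projective morphism of regular schemes, $h$ is a
local complete intersection, so it induces a pull-back on Chow groups
\cite[\S6.6, \S20.1]{Ful}. Define
$$\kappa:\CH^2(\CY)\to\CH^2(\CX),\qquad
\kappa(z)=g_*\bigl((h^*z)|_{\CW_U}\bigr).$$

For a suitable $m$, the schemes $\CW$, $\CX$ and $\CY$ are smooth and
proper over $\ZZ[1/m]$, and $\tilde X$ extends to an iterated blow-up
$\tilde\CX$ of $\CX[1/m]$ along finite \'etale $\ZZ[1/m]$-schemes,
through which $g$ and $h$ factor. Over $\ZZ[1/m]$ the projection formula
gives $\kappa=d'b_*\psi^*$ and $\psi_*\psi^*=d$. By the blow-up formula,
the kernel of $b_*$ on $\CH^2(\tilde\CX)$ is the sum of the Picard groups
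of the centres, and so has finite order $m_1$. Let $m_2$ be the order of
$\CH^2(\CX)_\tors$, which is finite by Proposition~\ref{prop:fin}.

If $z\in\CH^2(\CY)_\tors$, then $m_2\kappa(z)=0$. Hence
$m_1m_2d'\psi^*z=0$, and $m_1m_2dd'z$ restricts to zero on $\CY[1/m]$.
By Lemma~\ref{lem:fg}(1), it lies in a finite group which does not
depend on $z$.
\end{proof}

\section{Relations among vertical cycles}\label{sec:rel}

In this section we use Shimura curves to produce torsion elements of
$\Sigma$. We write $\Fr_v$ for the Frobenius endomorphism of a variety
over the residue field at $v$, and $\Gamma_v=\Gamma(\Fr_v)\subset\CX_v$.

\begin{theorem}\label{thm:rel}
Suppose that $[F:\QQ]$ is odd or that $S\neq\emptyset$. If $v\in U$ is a
place of ordinary reduction, then $\varepsilon\Pic(\CX_v)$ has finite
image in $\CH^2(\CX)$.
\end{theorem}

By (\ref{eq:pic}), $\varepsilon\Pic(\CX_v)$ is infinite cyclic. It
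contains the non-zero elements $\varepsilon\Gamma(\Fr_v^r)$ for
$r\geq1$, since no power of $\Fr_v$ lies in $\ZZ$. If $v'$ is a place of
residue degree $r$ over $v$ in a finite extension of $F$, then
push-forward sends $\Gamma_{v'}$ to $r\,\Gamma(\Fr_v^r)$. It is
therefore enough to prove that $\varepsilon\Gamma_v$ has finite order
after replacing $F$ by a finite extension.

If $S\neq\emptyset$, we pass to the field $F'$ of \S\ref{ss:selmer}.
Otherwise $[F:\QQ]$ is odd, and we pass to the fixed field of a Sylow
$2$-subgroup of $\Gal(F'/F)$. If the resulting field is $\QQ$, we replace
it by a cyclic cubic field. The hypothesis of the theorem is preserved,
and we may now assume that $E$ is modular and that $F\neq\QQ$.

\subsection{Shimura curves}\label{ss:shim}

There is a quaternion algebra $D$ over $F$ which is split at exactly one
real place, and whose ramified finite places, if any, lie in $S$. For an
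open compact subgroup $H=\prod H_w$ of $(D\otimes\hat\ZZ)^\times$, let
$Y=Y_H$ be the Shimura curve of level $H$. It is a smooth projective
connected curve over $F$. Let $g$ be the element which is
$\diag(\varpi_v,1)$ at $v$ and $1$ elsewhere, and put
$C=Y_{H\cap gHg^{-1}}$. We denote by $a,b:C\to Y$ the natural projection
and the map defined by $g$.

We recall the facts we need. The automorphic representation attached to
$E$ is special at the places in $S$, so it transfers to $D^\times$. By
\cite[\S\S3.1--3.2]{YZZ} and Faltings' isogeny theorem, the finite part
of the transfer is realized over $\QQ$ on the morphisms $Y_H\to E$ which
annihilate the Hodge classes. We can thus fix a level $H$ which is
maximal at every $w\in U$, and a non-constant morphism $\phi:Y\to E$,
invariant under the centre, with the following property.
\begin{itemize}
\item[(S1)] There are $m,m'\in\QQ$ such that for all $y\in Y(\bar F)$,
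the divisors $\phi_*b_*a^*y$ and $\phi_*a_*b^*y$ have sums $m\phi(y)$
and $m'\phi(y)$ in $E(\bar F)\otimes\QQ$.
\end{itemize}
This says that $\phi$ is an eigenvector for the spherical Hecke algebra
at $v$, and it remains true if $H$ is made smaller away from $v$. The
next two statements are due to Carayol \cite[\S5, \S10]{Ca}; see also
\cite[\S10]{Ja}. We write $\CO_w$ for the ring of integers of $F_w$.
\begin{itemize}
\item[(S2)] If $w\in U$, then a Shimura curve whose level is maximal at
$w$ and sufficiently small away from $w$ has a smooth proper model over
$\CO_w$.
\item[(S3)] Let $H$ be maximal at $v$ and sufficiently small away from
$v$, and let $\CY$ be the smooth model of $Y$ over $\CO_v$. Then $C$ has
a regular proper model $\CC$ such that $a$ and $b$ extend to finite maps
$\CC\to\CY$. Its special fibre is reduced, and is the union of two
curves $C_1$ and $C_2$ which meet in finitely many points. On $C_1$, the
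map $a$ is an isomorphism onto the special fibre of $\CY$ and
$b=\Fr_v\circ a$, up to the action of the centre. The same holds on $C_2$
with $a$ and $b$ exchanged.
\end{itemize}

\subsection{Boundary maps}

Let $\CG=\bigoplus_ZF(Z)^\times\otimes\QQ$, where $Z$ runs over the
integral curves in $X$. For $x\in\CG$ we write $\dv x$ for its divisor,
a zero-cycle on $X$ with rational coefficients. Taking divisors on the
closures of the curves $Z$ in $\CX$, we obtain the closure of $\dv x$
together with a vertical cycle. We let
$\partial_wx\in\Pic(\CX_w)\otimes\QQ$ be the class of the part of this
vertical cycle above $w\in U$. By the definition of rational equivalence,
\begin{equation}\label{eq:rel}
\dv x=0\quad\Longrightarrow\quad
\sum_{w\in U}\partial_wx=0\ \text{ in }\CH^2(\CX)\otimes\QQ.
\end{equation}
The maps $\dv$ and $\partial_w$ commute with $\varepsilon$.

A finite morphism $\gamma:C\to X$ and a function $u\in F(C)^\times$
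define an element of $\CG$, namely the norm of $u$ on $\gamma(C)$. Its
divisor is $\gamma_*\dv u$. If $\gamma$ extends to a regular proper model
$\CC$ of $C$ over $\CO_w$, then its boundary at $w$ is the push-forward
of the vertical part of the divisor of $u$ on $\CC$.

\begin{lemma}\label{lem:fibre}
In this situation, let $Z_0$ be the special fibre of a connected
component of $\CC$. Then $\varepsilon\gamma_*Z_0=0$ in $\Pic(\CX_w)$.
\end{lemma}

\begin{proof}
The class $\gamma_*Z_0$ is the specialization of a class in
$\Pic(X_{F_w})$. Since $\End(E_{F_w})=\ZZ$, this group is killed by
$\varepsilon$, by (\ref{eq:pic}).
\end{proof}

\subsection{The construction}

Choose a non-zero rational differential form $\eta$ on $Y$, and put
$$\gamma=(\phi\circ a,\phi\circ b):C\to X,\qquad
u=\frac{a^*\eta}{b^*\eta}\in F(C)^\times.$$
Let $x\in\CG$ be the element defined by $\gamma$ and $u$. If we replace
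$H$ by a smaller group, and $\phi$ and $\eta$ by their pull-backs, then
$x$ is multiplied by a positive integer. In the proof of each of the
next three lemmas we are therefore free to choose the level separately.

\begin{lemma}\label{lem:horiz}
There is an element $x'\in\CG$, supported on fibres of the two
projections $X\to E$, such that $\dv\varepsilon(x-x')=0$.
\end{lemma}

\begin{proof}
Make $H$ smaller away from $v$, so that $a$ and $b$ are \'etale. Then
$\dv u=a^*(\dv\eta)-b^*(\dv\eta)$. Let $y$ be a closed point of $Y$ with
residue field $L$, and let $P=\phi(y)\in E(L)$. The cycle
$\gamma_*a^*y$ is the push-forward from $X_L$ of
$\{P\}\times\mathfrak d$, where by (S1) the divisor $\mathfrak d$ has
sum $mP$ in $E(L)\otimes\QQ$. Modulo rational multiples of divisors of
functions on $\{P\}\times E$, the cycle $\{P\}\times\mathfrak d$ is thus
a combination of the points $(P,P)$ and $(P,0)$. The first is fixed by
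$s$ and the second by $\sigma_2$, so both are killed by $\varepsilon$.
The cycles $\gamma_*b^*y$ are treated in the same way, using the other
projection.
\end{proof}

\begin{lemma}\label{lem:away}
If $w\in U$ and $w\neq v$, then $\varepsilon\partial_wx=0$.
\end{lemma}

\begin{proof}
Make $H$ smaller away from $w$. The level of $C$ is maximal at $w$, so by
(S2) it has a smooth proper model $\CC$ over $\CO_w$. The map $\gamma$
extends to $\CC$ by the N\'eron mapping property. Every vertical prime
divisor on $\CC$ is the special fibre of a connected component, and
Lemma~\ref{lem:fibre} applies.
\end{proof}

\begin{lemma}\label{lem:atv}
We have $\varepsilon\partial_vx=c\,\varepsilon\Gamma_v$ with
$c\in\QQ^\times$.
\end{lemma}

\begin{proof}
Make $H$ smaller away from $v$, and use the models in (S3). The map
$\phi$ extends to $\CY$, and hence $\gamma$ extends to $\CC$. Let $Z$ be
an irreducible component of the special fibre of $\CC$. Since $\CC$ is
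smooth at the generic point of $Z$, we can measure the order of a
relative differential form along $Z$, and
$$\ord_Z(a^*\eta)=\ord_{a(Z)}(\eta)+r_a(Z).$$
Here $r_a(Z)\geq0$, with equality if and only if $a$ is separable on $Z$.
Define $r_b(Z)$ in the same way. By (S3) we have $r_a=0<r_b$ on $C_1$,
and $r_b=0<r_a$ on $C_2$.

As $\CY$ is smooth and proper, the integers $\ord_{a(Z)}(\eta)$ and
$\ord_{b(Z)}(\eta)$ depend only on the connected component of $\CC$
which contains $Z$. By Lemma~\ref{lem:fibre} they contribute nothing to
$\varepsilon\partial_vx$, so that
$$\varepsilon\partial_vx=\sum_{Z\subset C_2}r_a(Z)\,\varepsilon\gamma_*Z
-\sum_{Z\subset C_1}r_b(Z)\,\varepsilon\gamma_*Z.$$
Since $Y$ is connected, $\phi$ has positive degree on each of its
geometric components, and hence on each component of the special fibre
of $\CY$. It commutes with $\Fr_v$ and is invariant under the centre. So
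$\gamma_*Z$ is a positive multiple of $\Gamma_v$ if $Z\subset C_1$, and
of $s\Gamma_v$ if $Z\subset C_2$. As $\varepsilon s=-\varepsilon$, every
term above is a strictly negative multiple of $\varepsilon\Gamma_v$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rel}]
Each $\partial_wx'$ is a combination of fibres of the two projections,
so $\varepsilon\partial_wx'=0$. Applying (\ref{eq:rel}) to
$\varepsilon(x-x')$, we deduce from the three lemmas that
$\varepsilon\Gamma_v=0$ in $\CH^2(\CX)\otimes\QQ$.
\end{proof}

\begin{remark}\label{rem:Q}
The three lemmas do not use the assumption that $v$ is ordinary. If
$F=\QQ$ and $\ell$ is any good prime, then $\varepsilon\Gamma_\ell$ spans
$\varepsilon\Pic(\CX_\ell)\otimes\QQ$, and we can choose the cubic field
so that $\ell$ splits in it. We recover the theorem of \cite{Mi} and
\cite{Fl2} that $\varepsilon\Sigma$ is a torsion group. For general $F$
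there can be supersingular places at which $\varepsilon\Pic(\CX_v)$ has
rank three. We do not know whether these cycles have finite order, and
we shall not need to.
\end{remark}

\section{The class number formula}\label{sec:cnf}

In this section we combine the upper bound of \S\ref{sec:tw} with the
cycles of \S\ref{sec:rel}. Throughout, $p$ is an admissible prime and
$\rho:G_F\to\GL_2(\ZZ_p)$ is the representation on $T_pE$. The modules
$W/p$ and $T/p$ are absolutely irreducible, so $H^1(F,T)$ is
torsion-free, and $H^1_f(F,T)=0$ by Theorem~\ref{thm:selmer}. Let
$\mathcal P$ be the set of places $v\in U$ of ordinary reduction with
$v\nmid p$. It has density one, as $E$ has no complex multiplication.

\subsection{Galois cohomology}

\begin{lemma}\label{lem:cheb}
A class in $H^1(F,A^*)$ which is trivial at every $v\in\mathcal P$ is
zero.
\end{lemma}

\begin{proof}
We may assume that the class is killed by $p$, so that it is represented
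by a cocycle $c$ with values in $W/p$. If $\rho(g)$ is not scalar, let
$Y_g$ generate the rank one module $W^g$. We claim that
\begin{equation}\label{eq:trace}
\tr(Y_g\,c(g))\equiv0\pmod p .
\end{equation}
If $g$ is a Frobenius element at a place in $\mathcal P$, this holds
because $p^{-1}c(g)\in(g-1)A^*$. The condition is locally constant on the
open set where $\rho$ is not scalar, so the claim follows from the
Chebotarev density theorem.

Let $h\in\ker\rho$. Comparing (\ref{eq:trace}) for $g$ and $hg$, we find
that $c(h)$ is orthogonal to all the $Y_g$. These span $W$, so $c(h)=0$,
and $c$ is a cocycle on $\GL_2(\ZZ_p)$. On the kernel of reduction
modulo $p$ it is an equivariant homomorphism. Hence there is
$\mu\in\FF_p$ with $c(1+pY)=\mu\,(Y-\frac12\tr Y)$ for all
$Y\in M_2(\ZZ_p)$. Taking $Y=\diag(1,-1)$ in (\ref{eq:trace}) gives
$\mu=0$.

It remains to see that $H^1(\GL_2(\FF_p),W/p)=0$. This group embeds in
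the invariants of the diagonal torus in $H^1(N,W/p)$, where $N$ is the
group of upper unipotent matrices. If $p=3$, then $W/p$ is free over
$\FF_3[N]$. If $p\geq5$, then $H^1(N,W/p)=\Hom(N,(W/p)_N)$ is a line on
which $\diag(a,d)$ acts by the non-trivial character $(d/a)^2$.
\end{proof}

For a finite subset $P\subset\mathcal P$, let $H^1_P(F,T)$ be the group
of classes which lie in $H^1_f(F_v,T)$ for all $v\notin P$. By
(\ref{eq:res}) and Poitou--Tate duality \cite[Thm.~1.7.3]{Ru}, the
sequence
\begin{equation}\label{eq:PT}
0\to H^1_P(F,T)\to\bigoplus_{v\in P}T(-1)^{\Frob_v}
\to H^1_f(F,A^*)^\vee
\end{equation}
is exact, where ${}^\vee$ is the Pontryagin dual. The last map is dual to
restriction at the places in $P$. By Lemma~\ref{lem:cheb} and the
finiteness of $H^1_f(F,A^*)$, it is surjective when $P$ is large enough.

\subsection{The isomorphism}

\begin{theorem}\label{thm:main}
Suppose that $[F:\QQ]$ is odd or that $S\neq\emptyset$, and let $p$ be
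admissible.
\begin{enumerate}
\item The map $\theta$ restricts to an isomorphism
$\Cl(E)\{p\}\cong H^1_f(F,A)=\sha(T)$.
\item If $p\nmid\prod_{v\in S}n_v$, then
$\Cl(E)\{p\}=\varepsilon\CH^2(\CX)\{p\}$.
\item The group $\Cl(E)\{p\}$ is generated by the $p$-primary components
of the cycles $\varepsilon\Gamma(x)$, where $v\in\mathcal P$ and
$x\in\End(\CE_v)$ has trace zero. A finite sum
$\sum_v\varepsilon\Gamma(x_v)$ of such cycles has order prime to $p$ if
and only if
$$\sum_v\tr\bigl(x_v\,c(\Frob_v)\bigr)=0\quad\text{in }\QZ$$
for every $c\in H^1_f(F,A^*)$.
\end{enumerate}
\end{theorem}

\begin{proof}
We begin with the upper bound. Let $z\in\varepsilon\CH^2(\CX)\{p\}$.
Since $p$ is odd and unramified in $F$, we have $c_v=0$ for all $v\in U$.
So $\theta(z)$ lies in $H^1_f(F_v,A)$ for these $v$, by
Corollary~\ref{coro:local}(1). The same holds at $v\in S$ if
$p\nmid n_v$. Suppose instead that $z\in\Sigma$. By (\ref{eq:bock}) for
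$X$, the class $\theta(z)$ is then in the image of
$\HM^3(X,\ZZ(2))\otimes\QZ$, and Corollary~\ref{coro:local}(2) shows that
it lies in $H^1_f(F_v,A)$ for every $v\in S$. We have proved that
\begin{equation}\label{eq:upper}
\theta:\Cl(E)\{p\}\hookrightarrow H^1_f(F,A),
\end{equation}
and that under the hypothesis of (2), $\theta$ embeds all of
$\varepsilon\CH^2(\CX)\{p\}$ in $H^1_f(F,A)$.

We turn to the lower bound. For $v\in\mathcal P$ put
$L_v=\varepsilon\Pic(\CX_v)\otimes\ZZ_p$. By (\ref{eq:pic}), this is the
trace zero part of $\End(\CE_v)\otimes\ZZ_p$. The cycle class, followed
by the map $\xi\mapsto f_*(\xi\cup t_1\cup t_2)$ on $\CX_v$, gives a
homomorphism
\begin{equation}\label{eq:tate}
L_v\to T(-1)^{\Frob_v}.
\end{equation}
Identify $T(-1)=\Hom(W,\ZZ_p)$ with $W$ by the trace form. Up to a unit
which does not depend on $v$, (\ref{eq:tate}) then sends an endomorphism
to its action on $T_pE$. It is therefore bijective, by Tate's
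theorem~\cite{Ta1}.

Let $P\subset\mathcal P$ be finite, and put
$$M_P=\varepsilon\HM^3(\CX_{U\setminus P},\ZZ(2))\otimes\ZZ_p.$$
By Corollary~\ref{coro:local}(2), the regulator maps $M_P$ into
$H^1_P(F,T)$. Let $C_P$ be the image of $\bigoplus_{v\in P}L_v$ in
$\CH^2(\CX)\otimes\ZZ_p$. By Theorem~\ref{thm:rel}, $C_P$ is a subgroup
of $\Cl(E)\{p\}$. The localization sequences in motivic and \'etale
cohomology are compatible, so we obtain a diagram with exact rows,
commutative up to sign:
\begin{equation}\label{eq:diagram}
\begin{CD}
M_P @>>> \bigoplus_{v\in P}L_v @>>> C_P @>>> 0\\
@VV{\cl}V @VV{\cong}V @VV{\mathrm{rec}}V\\
H^1_P(F,T) @>>> \bigoplus_{v\in P}T(-1)^{\Frob_v} @>>>
H^1_f(F,A^*)^\vee .
\end{CD}
\end{equation}
The map $\mathrm{rec}$ is defined by the diagram, and it is surjective
for large $P$. For such $P$, Theorem~\ref{thm:selmer}(2) and
(\ref{eq:upper}) give
$$\#H^1_f(F,A^*)\leq\#C_P\leq\#\Cl(E)\{p\}\leq\#H^1_f(F,A)
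=\#H^1_f(F,A^*).$$
Equality holds throughout, which proves (1) and (2). It also shows that
$C_P=\Cl(E)\{p\}$ and that $\mathrm{rec}$ is bijective. This is (3),
since the local pairing of an unramified class $c$ with a class of
residue $x\in W^{\Frob_v}$ is $\pm\tr(x\,c(\Frob_v))$.
\end{proof}

The next statement is an integral form of the surjectivity in the
conjecture of Bloch and Kato on the $p$-adic regulator
\cite[Conj.~5.3]{BK}.

\begin{coro}\label{coro:reg}
Under the hypotheses of Theorem~\ref{thm:main}, the regulator
$$\HM^3(\CX_{U\setminus P},\ZZ(2))\otimes\ZZ_p\to H^1_P(F,T)$$
is surjective for every finite subset $P\subset\mathcal P$.
\end{coro}

\begin{proof}
The map $\mathrm{rec}$ is injective for large $P$, and hence for all $P$.
The first map in the bottom row of (\ref{eq:diagram}) is injective by
(\ref{eq:PT}). The assertion follows by a diagram chase.
\end{proof}

\subsection{Elliptic curves over $\QQ$}\label{ss:Q}

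Now let $E$ be a semistable elliptic curve over $\QQ$, of conductor $N$
and modular degree $m_E$. Let $\Omega$ be the covolume of the period
lattice of a N\'eron differential. For $\ell\mid N$ with $\ell\neq p$,
the $G_{\QQ_\ell}$-module $A$ contains $\QZ(2)$, and we put
$$t_\ell=\bigl[H^0(\QQ_\ell,A):H^0(\QQ_\ell,\QZ(2))\bigr].$$
If $p\nmid n_\ell$, then $\QZ(2)$ is the whole module of inertia
invariants in $A$, so that $t_\ell=1$.

\begin{theorem}\label{thm:formula}
Let $p\nmid N$ be admissible. Then the three numbers
$$\#(\varepsilon\Sigma)\{p\}\cdot\prod_{\ell\mid N}t_\ell,\qquad m_E,
\qquad\frac{N\,L(\Sym^2E,2)}{2\pi\,\Omega}$$
have the same $p$-adic valuation.
\end{theorem}

\begin{proof}
By the formula of Rankin and Shimura, $m_E$ is the product of the third
number and the square of the Manin constant (see \cite{Wat}). Since
$E[p]$ is irreducible, $E$ is isogenous to the optimal curve in its class
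by an isogeny of degree prime to $p$. The Manin constant is thus prime
to $p$, by \cite[Cor.~4.1]{Ma}. It remains to compare the first two
numbers. By Remark~\ref{rem:Q} and Theorems~\ref{thm:main}
and~\ref{thm:selmer}(2), the group $(\varepsilon\Sigma)\{p\}$ has the
same order as $H^1_f(\QQ,A^*)$.

Let $H^1_N(\QQ,A^*)$ be the Selmer group with no conditions at the primes
dividing $N$. We apply \cite[Thm.~0.2]{DFG}, together with the formula
for the congruence ideal in \S6.4 of the long version of that paper.
These state that if $p\nmid2N$, and $E[p]$ is absolutely irreducible
over the quadratic subfield of $\QQ(\mu_p)$, then the length of
$H^1_N(\QQ,A^*)$ is the valuation of
$$\eta_E\prod_{\ell\mid N}(1-\ell^{-2}).$$
Here $\eta_E$ is the ideal generated by the values of the Poincar\'e
pairing on the sublattice of $H^1(X_0(N),\ZZ_p)$ cut out by the newform
of $E$. This sublattice is the pull-back of $H^1(E,\ZZ_p)$ under the
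modular parametrization, so $\eta_E=m_E\ZZ_p$.

For $\ell\mid N$ we have $H^1_f(\QQ_\ell,A^*)=0$. As $H^1_f(\QQ,T)=0$,
Poitou--Tate duality gives an exact sequence
$$0\to H^1_f(\QQ,A^*)\to H^1_N(\QQ,A^*)\to
\bigoplus_{\ell\mid N}H^1(\QQ_\ell,A^*)\to0.$$
The representation $T\otimes\QQ$ of $G_{\QQ_\ell}$ has no cohomology, so
$H^1(\QQ_\ell,A^*)$ is dual to $H^1(\QQ_\ell,T)\cong H^0(\QQ_\ell,A)$.
The order of this group is $t_\ell$ times the $p$-part of $\ell^2-1$.
The theorem follows on comparing orders.
\end{proof}

For example, the curve $y^2+y=x^3+x^2-2x$ has conductor and discriminant
$389$, is alone in its isogeny class, and has modular degree $40$
\cite{Cr}. Every prime $p\geq5$ is admissible for it, by \cite{Se}, and
$t_{389}=1$. Hence $\varepsilon\CH^2(\CX)\{5\}$ is cyclic of order $5$
and is generated by vertical cycles, while
$\varepsilon\CH^2(\CX)\{p\}=0$ for all $p\geq7$ with $p\neq389$.

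\end{document}
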